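# Sharp global well-posedness of the periodic KP-II equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-II equation on $\mathbb T^2$ is globally well-posed in $H^{s,0}$ for all $-\frac12\le s<0$ and data of any size. This includes the scaling-critical space. For every $s<-\frac12$ we prove norm inflation, so the threshold is sharp. Previously, global well-posedness was known in $L^2$, local well-posedness for $s>-\frac1{90}$, and norm inflation for $s<-1$. We construct the flow as a limit of iterated Bäcklund transformations.

## 1. Introduction

We study real solutions with zero $x$-mean of

$$U_t+U_{xxx}+\partial_x^{-1}U_{yy}=UU_x\qquad\text{on }(\mathbb R/2\pi\mathbb Z)^2 .$$

The substitution $U=6u(t,x,\sqrt3\,y)$ gives

$$u_t+u_{xxx}+3\partial_x^{-1}u_{yy}=6uu_x\qquad\text{on }\mathbb T^2=\mathbb R/2\pi\mathbb Z\times\mathbb R/\ell\mathbb Z,\tag{KP}$$

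with $\ell=2\pi\sqrt3$. Frequencies are written $k=(\xi,\eta)$, and the norm of $H^{s,0}$ is given by

$$\|u\|_s^2=\sum_k\max(1,|\xi|)^{2s}|\hat u(k)|^2 .$$

Let $\mathcal H^s$ be the space of real elements of $H^{s,0}$ with zero $x$-mean. Let $\mathcal C$ be the space of real $C^\infty$ functions with zero $x$-mean. The scaling-critical exponent is $s=-\frac12$.

### Previous results

Bourgain [1] proved global well-posedness in $L^2(\mathbb T^2)$ and in all higher Sobolev spaces. In particular, each $u\in\mathcal C$ generates a global smooth solution $S(t)u$, which is unique by the $L^2$ energy estimate. This is the only result on the Cauchy problem that we use.

Herr, Schippa and Tzvetkov [2] proved local well-posedness in $\mathcal H^s$ for $s>-\frac1{90}$, and local-in-time a priori bounds for $s>-\frac1{20}$. To our knowledge these are the best positive results on the torus. They also observe that the flow is not $C^3$ for $s<-\frac14$, and they leave open whether the integrable methods developed for KdV extend to two dimensions. Carles [3] proved norm inflation in $H^{s,0}$ for $s<-1$ and pointed out the gap between this exponent and the scaling exponent.

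On $\mathbb R^2$, where linear waves disperse, Hadac, Herr and Koch [4] proved well-posedness in $\dot H^{-1/2,0}$, globally for small data. Chen [5] recently proved scattering on $\mathbb R^2$ for large localized $L^2$ data.

### New results

**Theorem 1.** *Let $-\frac12\le s<0$.*

1. *The flow $S$ extends uniquely from $\mathbb R\times\mathcal C$ to a jointly continuous map $\mathbb R\times\mathcal H^s\to\mathcal H^s$, and the maps $S(t)$ form a group.*
2. *If $Q\subset\mathcal H^s$ is precompact, then so is $\{S(t)u:\ t\in\mathbb R,\ u\in Q\}$.*
3. *If $s>-\frac12$, then $\sup_{t\in\mathbb R}\|S(t)u\|_s\le C_s(1+\|u\|_s)^{6/(2s+1)}\|u\|_s$.*

**Theorem 2.** *Let $s<-\frac12$. There are $u_j\in\mathcal C$ and $t_j\to0$ such that $\|u_j\|_s\to0$ and $\|S(t_j)u_j\|_s\to\infty$.*

Well-posedness is meant in the same sense as in [2] and [6]. By density, our flow agrees with those of [1] and [2] wherever they are defined.

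### Method

We use the Lax pair of Dryuma [7] and the associated Miura map, which is a forced Burgers equation with $y$ as time. This map was used to study line solitons by Mizumachi and Tzvetkov [8] and, at critical regularity, by Pompili [9]. It gives a positive conserved quantity $\alpha(\kappa;u)$ for each large real $\kappa$. In the spirit of [10, 11], we show that the tails of $\int\alpha\,d\kappa$ control compactness in $\mathcal H^{-1/2}$.

For convergence we follow the commuting flows strategy of Killip and Vişan [6], but we replace their Hamiltonian flows by Darboux–Bäcklund maps $B_\kappa$ [12]. Formally, $B_\kappa$ is a shift of the times of the KP hierarchy (Miwa [13]). Up to a translation it should therefore approximate $S(1/(12\kappa^3))$. Our main estimate, Proposition 7, justifies this at critical regularity with relative error $\kappa\,\alpha(\kappa;u)+o(1)$. The quantity $\kappa\alpha$ is conserved, and it tends to zero along a sequence because $\alpha$ is integrable.

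### Notation

All integrals over the torus are normalized, and $\langle f\rangle$ is the mean of $f$. The operator $\Pi_0$ takes the $x$-mean, and $\Pi=1-\Pi_0$. From now on, sums over $k$ run over the set $\Lambda$ of frequencies with $\xi\ne0$. We write $p=\partial_x^{-1}u_y$.

## 2. The Miura map

For $\kappa\in\mathbb C$, the operator $M_\kappa=2\kappa+\partial_x-\partial_x^{-1}\partial_y$ has symbol $2\kappa-z_k$, where $z_k=\eta/\xi-i\xi$. Put

$$d_\kappa(k)=|2\kappa-z_k|,\qquad q(\kappa;u)=\|M_\kappa^{-1}u\|_{L^2}^2=\sum_k d_\kappa^{-2}|\hat u|^2 .$$

The *Miura equation* for an unknown $v=\Pi v$ is

$$M_\kappa v+\Pi(v^2)=u.\tag{M}$$

For real $\kappa$ we have $d_\kappa\ge|\xi|$, and we define

$$\|v\|_{X_\kappa}^2=\sum_k d_\kappa|\hat v|^2,\qquad \|f\|_{X_\kappa^*}^2=\sum_k d_\kappa^{-1}|\hat f|^2 .$$

Then $M_\kappa:X_\kappa\to X_\kappa^*$ is an isometry. Also $\|v\|_{1/2}\le\|v\|_{X_\kappa}$ and $\|f\|_{X_\kappa^*}\le\|f\|_{-1/2}$.

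**Lemma 3.** *Uniformly in $\kappa\in\mathbb R$, for complex-valued $v=\Pi v$ and $f$,*

$$\|v\|_{L^3}+\|v\|_{L^4_yL^2_x}\lesssim\|v\|_{X_\kappa},\qquad \|\Pi f\|_{X_\kappa^*}\lesssim\|f\|_{L^{3/2}},\qquad \|M_\kappa^{-1}\Pi f\|_{L^2}\lesssim\|f\|_{L^{6/5}} .$$

*Proof.* Write $v=\sum_\xi v_\xi(y)e^{i\xi x}$. Let $\eta_\xi$ be a $y$-frequency nearest to $2\kappa\xi$, so that $1+|\eta-\eta_\xi|\lesssim|\xi|d_\kappa$. Apply the one-dimensional Sobolev inequality in $x$, then Minkowski's inequality, then the Sobolev inequality in $y$ to $e^{-i\eta_\xi y}v_\xi$. For $2\le a,b<\infty$ this gives

$$\|v\|_{L^a_yL^b_x}^2\lesssim\sum_k|\xi|^{1-2/b}(|\xi|d_\kappa)^{1-2/a}|\hat v|^2\le\sum_k d_\kappa^{\,3-4/a-2/b}|\hat v|^2 .$$

The choices $(a,b)=(3,3)$ and $(4,2)$ give the first estimate. The other two are dual to the cases $(3,3)$ and $(6,6)$. ∎

**Lemma 4.** *There is $\delta>0$ with the following property. If $\kappa$ and $u$ are real and $\|u\|_{X_\kappa^*}<\delta$, then (M) has a unique solution $v_\kappa(u)$ with $\|v_\kappa(u)\|_{X_\kappa}\le2\delta$. It is real and continuous in $\kappa$, and*

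$$\|v_\kappa(u)-v_\kappa(u')\|_{X_\kappa}\le2\|u-u'\|_{X_\kappa^*},\qquad v_\kappa(0)=0.\tag{2.1}$$

*The quantity $\alpha(\kappa;u)=\langle v_\kappa(u)^2\rangle$ satisfies*

$$\tfrac12q(\kappa;u)\le\alpha(\kappa;u)\le2q(\kappa;u).\tag{2.2}$$

*If $u$ is smooth in $(t,x,y)$, then so is $v_\kappa(u)$.*

*Proof.* By Lemma 3, $\|M_\kappa^{-1}\Pi(vv')\|_{X_\kappa}\lesssim\|v\|_{X_\kappa}\|v'\|_{X_\kappa}$. The contraction principle gives existence, uniqueness, (2.1) and smooth dependence on $u$. It also gives continuity in $\kappa$, since $d_{\kappa'}\le(1+2|\kappa-\kappa'|)d_\kappa$. Next,

$$\|v-M_\kappa^{-1}u\|_{L^2}\lesssim\|v\|_{L^3}\|v\|_{L^2}\lesssim\delta\|v\|_{L^2},$$

which proves (2.2) for small $\delta$.

The map $v_\kappa$ commutes with translations. So if $u$ is smooth, the map $(t,x_0,y_0)\mapsto v_\kappa(u(t))(\cdot+x_0,\cdot+y_0)$ is smooth into $L^2$. Hence $v_\kappa(u)$ is smooth. ∎

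For $R\ge1$ define the norm

$$[u]_R^2=\int_{|\kappa|\ge R}q(\kappa;u)\,d\kappa .$$

We need four elementary facts. In the second, $\Theta\subset\mathbb R$ is any measurable set.

$$\int_{\mathbb R}q\,d\kappa=\frac\pi2\|u\|_{-1/2}^2,\qquad \|u\|_{-1/2}^2\le(1+|\mathbb R\setminus\Theta|)\int_\Theta q\,d\kappa,\tag{2.3}$$

$$\|u\|_{X_\kappa^*}^2\le2[u]_R^2\ \text{ for }|\kappa|\ge R,\qquad \sum_{|z_k|\ge2R}\frac{|\hat u|^2}{|\xi|}\le\frac4\pi[u]_R^2 .\tag{2.4}$$

Each is proved one frequency at a time.

- The first is a direct integration.
- For the second, rearrangement gives $\int_\Theta d_\kappa^{-2}d\kappa\ge(|\xi|+|\mathbb R\setminus\Theta|)^{-1}$.
- For the third, integrate $d_{\kappa'}^{-2}\ge(d_\kappa+2|\kappa'-\kappa|)^{-2}$ over the half-line from $\kappa$ away from $0$.
- For the fourth, $2|\xi|\int_{-R}^Rd_\kappa^{-2}d\kappa$ is the angle under which $[-2R,2R]$ is seen from $z_k$. This angle is at most $\pi/2$ when $|z_k|\ge2R$.

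Only finitely many $k$ satisfy $|z_k|<2R$, and $[u]_R\to0$ as $R\to\infty$ for each $u\in\mathcal H^{-1/2}$. Thus (2.3) and (2.4) imply

$$Q\subset\mathcal H^{-1/2}\text{ is precompact}\iff\lim_{R\to\infty}\sup_{u\in Q}\,[u]_R=0.\tag{2.5}$$

## 3. Conservation laws and Bäcklund maps

We use the following form of the maximum principle.

**(MP)** *Let $c,\rho$ be smooth real functions on $\mathbb T^2$ with $\rho_y=\rho_{xx}+(c\rho)_x$. If $\langle\rho\rangle=0$, then $\rho=0$. If $\langle\rho\rangle>0$, then $\rho>0$.*

Indeed, the evolution in $y$ preserves the $x$-integral and makes nonzero nonnegative data strictly positive. If $\rho(\cdot,0)$ changed sign, evolving its positive and negative parts separately would give $\|\rho(\cdot,\ell)\|_{L^1}<\|\rho(\cdot,0)\|_{L^1}$. This contradicts periodicity. So $\rho(\cdot,0)$ has one sign, and (MP) follows.

For smooth $u$ set

$$L=\partial_y-\partial_x^2+u,\qquad P=-4\partial_x^3+6u\partial_x+3u_x+3p .$$

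A direct computation gives the Lax identity

$$[\partial_t-P,L]=u_t+u_{xxx}+3p_y-6uu_x.\tag{3.1}$$

Given $\kappa\in\mathbb C$ and a smooth solution $v$ of (M), define on $\mathbb R^2$

$$V=\kappa+v,\qquad W=\kappa x+\kappa^2y+\partial_x^{-1}v+\int_0^y\Pi_0(v^2)\,dy',\qquad\psi=e^W .$$

Then $W_x=V$, and (M) gives

$$W_y=V_x+V^2-u,\qquad L\psi=0,\qquad V_y=(V_x+V^2-u)_x.\tag{3.2}$$

If $V$ and $V'$ come from the same $u$, possibly with different parameters, then $V-V'$ solves the equation in (MP) with $c=V+V'$. In particular, for real $\kappa$, equation (M) has at most one smooth real solution.

**Lemma 5.** *Let $u(t)$ be a smooth solution of (KP), let $\kappa\in\mathbb C$, and let $v(t)$ be a smooth family of solutions of (M). Assume that at each time*

$$\rho=\Pi\rho\in C^\infty(\mathbb T^2),\quad\rho_y=\rho_{xx}+(2V\rho)_x\quad\Longrightarrow\quad\rho=0.\tag{3.3}$$

*By (MP), this holds whenever $V$ is real. Then $\langle v^2\rangle$ is constant in time, $(\partial_t-P)\psi=g(t)\psi$ for a function $g$ of $t$ alone, and*

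$$\partial_t\partial_x^{-1}v=\Pi\big[-4V_{xx}-6(V^2)_x-4V^3+6uV+3u_x+3p\big].\tag{3.4}$$

*Proof.* The bracket in (3.4) equals $P\psi/\psi$. Put $g=W_t-P\psi/\psi$. By (3.1), $L(g\psi)=0$, that is, $g_y=g_{xx}+2Vg_x$. The function $g$ is periodic in $x$, and

$$g(x,y+\ell)-g(x,y)=\ell\,\partial_t\langle v^2\rangle .$$

So (3.3) applies to $\rho=g_x$. It gives $g_x=0$, and then $g_y=0$. All three assertions follow. ∎

By (2.4), $v_\kappa(u)$ is defined whenever $[u]_R<\delta/2$ and $|\kappa|\ge R$. For such $u$ and $\kappa>R$, define

$$B_\kappa u=u-2\partial_xv_\kappa(u),\qquad(\Phi_\kappa u)(x,y)=(B_\kappa u)\Big(x+\frac1\kappa,\ y+\frac1{2\kappa^2}\Big).$$

By (2.1) and (2.4), these maps are Lipschitz in $\mathcal H^{-1/2}$, and

$$\|v_\kappa(u)\|_{X_\kappa}\le3[u]_\kappa,\qquad\|B_\kappa u-u\|_{-1/2}\le6[u]_\kappa.\tag{3.5}$$

Put $\delta_1=\delta/30$ and

$$\mathcal A_R=\Big\{u\in\mathcal C:\ [u]_R<\frac\delta2,\ \ \int_{|\lambda|\ge R}\alpha(\lambda;u)\,d\lambda<\delta_1^2\Big\}.$$

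By (2.2), $[u]_R\le\sqrt2\,\delta_1$ on $\mathcal A_R$. By (2.2) and (2.5), every subset of $\mathcal C$ that is precompact in $\mathcal H^{-1/2}$ lies in some $\mathcal A_R$. This is why no smallness assumption is needed.

**Proposition 6.** *Let $\kappa>R$. The maps $S(t)$, $B_\kappa$ and $\Phi_\kappa$ send $\mathcal A_R$ into itself and preserve $\alpha(\lambda;\cdot)$ for all real $|\lambda|\ge R$. On $\mathcal A_R$ we have $S(t)\Phi_\kappa=\Phi_\kappa S(t)$. Moreover, for $|\lambda|\ge R$ with $\lambda\ne\kappa$,*

$$v_\lambda(B_\kappa u)=v_\lambda(u)+\partial_x\log\rho,\qquad\rho=1+\frac{v_\kappa(u)-v_\lambda(u)}{\kappa-\lambda}>0.\tag{3.6}$$

*Proof. The flow.* As long as $[S(t)u]_R<\delta/2$, Lemma 5 shows that $\alpha$ is conserved, so $[S(t)u]_R\le\sqrt2\,\delta_1$. By continuity this holds for all $t$.

*The Bäcklund map.* Let $\tilde u=B_\kappa u$, and mark the objects built from $\tilde u$ with a tilde. By (3.5) and (2.3), $[\tilde u]_R\le9[u]_R<\delta/2$. Put $V=\kappa+v_\kappa(u)$ and $D=\partial_x-V$. By (3.2),

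$$\tilde LD-DL=-V_y+V_{xx}+2VV_x-u_x=0 .$$

The function $\rho$ in (3.6) has mean $1$, so it is positive by (MP). Let $\psi_\lambda=e^{W_\lambda}$ be built from $v_\lambda(u)$. Then $D\psi_\lambda=(\kappa-\lambda)\rho\psi_\lambda$ is annihilated by $\tilde L$. Hence $\tilde W=W_\lambda+\log\rho$ satisfies

$$\tilde W_y=\tilde W_{xx}+\tilde W_x^2-\tilde u .$$

Applying $\Pi$ shows that $\tilde v=v_\lambda(u)+\partial_x\log\rho$ solves (M) with parameter $\lambda$ and datum $\tilde u$. Uniqueness of smooth real solutions gives (3.6). Taking the mean instead gives $\lambda^2+\alpha(\lambda;u)=\lambda^2+\langle\tilde v^2\rangle$. So $\alpha(\lambda;\cdot)$ is preserved for $\lambda\ne\kappa$, and by continuity for $\lambda=\kappa$. In particular $\tilde u\in\mathcal A_R$. Translations preserve $\alpha$ and $\mathcal A_R$, so the same conclusions hold for $\Phi_\kappa$.

*Commutation.* Let $u$ now evolve by (KP). We have $\tilde p=p-2V_y$. The operator $(\partial_t-\tilde P)D-D(\partial_t-P)$ is a differential operator in $x$ alone. Its terms of order at least two cancel, and its first-order coefficient is $6(V_y-V_{xx}-2VV_x+u_x)=0$. It is therefore a multiplication operator. It annihilates $\psi_\kappa>0$, by Lemma 5 and $D\psi_\kappa=0$, so it vanishes. Consequently

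$$[\partial_t-\tilde P,\tilde L]D=D[\partial_t-P,L]=0 .$$

By (3.1), $\tilde u$ solves (KP). Thus $S(t)$ commutes with $B_\kappa$, and hence with $\Phi_\kappa$. ∎

## 4. One Bäcklund step

Fix $R$. For $[u]_R<\delta/2$ let

$$V=R+v_R(u),\qquad F(u)=\partial_x^{-1}v_R(u),$$

and let $G(u)$ be the right side of (3.4). For $k\in\Lambda$, write $F_k(u)$ and $G_k(u)$ for their Fourier coefficients.

The map $u\mapsto V$ is Lipschitz from $\mathcal H^{-1/2}$ to $H^{1/2,0}\cap L^3$. Therefore $F_k$ and $G_k$ are well defined, bounded and continuous on $\{[u]_R<\delta/2\}\subset\mathcal H^{-1/2}$. Here the product $uV$ is defined by the duality between $H^{-1/2,0}$ and $H^{1/2,0}$.

**Proposition 7.** *Let $Q\subset\mathcal A_R$ be precompact in $\mathcal H^{-1/2}$, let $k\in\Lambda$, and put $h=1/(12\kappa^3)$. As $\kappa\to+\infty$, uniformly for $u\in Q$,*

$$|F_k(\Phi_\kappa u)-F_k(u)-hG_k(u)|\le C_kh\big(\kappa\,\alpha(\kappa;u)+o(1)\big).$$

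*Proof.* All limits below are uniform on $Q$. We write $\mathcal E_j$ for any function whose $k$-th Fourier coefficient is bounded by $C_k\kappa^{-j}(\kappa\alpha(\kappa;u)+o(1))$.

Put $a=v_\kappa(u)$ and $w=F(u)$. By (3.5), (2.5) and Lemma 3,

$$a\to0\quad\text{in }H^{1/2,0}\cap L^3\cap L^4_yL^2_x,\tag{4.1}$$

while $V$ ranges over a precompact subset of this space. By (3.6) with $\lambda=R$,

$$F(B_\kappa u)=w+\Pi\log(1+f),\qquad f=\frac{a-V}\kappa>-1.\tag{4.2}$$

*Step 1: the logarithm.* We claim that

$$\big\|\log(1+f)-f+\tfrac12f^2-\tfrac13f^3\big\|_{L^1}=o(\kappa^{-3}).\tag{4.3}$$

The integrand is at most

$$C|f|^3\min(1,|f|)+\chi,\qquad\chi=\Big(\log\frac1{2(1+f)}\Big)_+ .$$

The mean of the first term is at most $C\kappa^{-3}\big\langle|a|^3+|V|^3\min(1,|V|/\kappa)\big\rangle$. This is $o(\kappa^{-3})$ by (4.1) and precompactness in $L^3$.

To treat $\chi$, fix $y$ and let $I_y=\{x:f(x,y)<-\frac12\}$. Then $|I_y|\lesssim\|f\|_{L^2_x}^2$. For large $\kappa$ the $x$-mean of $f$ is $-R/\kappa>-\frac12$, so $\chi(\cdot,y)$ vanishes somewhere. Hence

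$$\int\chi\,dx\lesssim|I_y|\int_{I_y}|\partial_x\log(1+f)|\,dx\lesssim\|f\|_{L^2_x}^3\|\partial_x\log(1+f)\|_{L^2_x}.$$

By (3.6), $\partial_x\log(1+f)=v_R(B_\kappa u)-v_R(u)$. Hölder's inequality in $y$, Lemma 3, (2.1) and (3.5) now give

$$\langle\chi\rangle\lesssim\kappa^{-3}\|a-V\|_{L^4_yL^2_x}^3\|B_\kappa u-u\|_{-1/2}=o(\kappa^{-3}).$$

This proves (4.3).

*Step 2: the terms containing $a$.* We have $\|a^2\|_{L^1}=\alpha(\kappa;u)$ and $\hat a(k)=(\hat u(k)-\widehat{a^2}(k))/(2\kappa-z_k)$. Together with (4.1), these give

$$a^2=\mathcal E_1,\qquad a=\frac u{2\kappa}+\frac{p-u_x}{4\kappa^2}+\mathcal E_2,\qquad(a-V)^3=-V^3+\mathcal E_0.\tag{4.4}$$

It remains to treat $aV$. Let $b=\partial_x^{-1}a$ and $\varphi=e^{-i(\xi x+\eta y)}$. Equation (M) reads $2\kappa a-u=b_y-a_x-\Pi(a^2)$. Multiply by $V\varphi$, integrate by parts, and use the last equation in (3.2):

$$\langle(2\kappa a-u)V\varphi\rangle=-\langle(a_x+\Pi(a^2))V\varphi\rangle-\langle bV\varphi_y\rangle+\langle(b\varphi)_x(V_x+V^2-u)\rangle .$$

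Each term on the right tends to zero by (4.1). For the last one, note that $(b\varphi)_x\to0$ in $H^{1/2,0}\cap L^3$, while $V_x-u$ is bounded in $H^{-1/2,0}$ and $V^2$ is bounded in $L^{3/2}$. Hence

$$aV=\frac{uV}{2\kappa}+\mathcal E_1.\tag{4.5}$$

*Step 3: collecting terms.* Inserting (4.3)–(4.5) into (4.2) gives

$$F(B_\kappa u)=w-\frac{w_x}\kappa+\frac{u-\Pi(V^2)}{2\kappa^2}+h\,\Pi\big[3p-3u_x+6uV-4V^3\big]+\mathcal E_3 .$$

By (M), $u-\Pi(V^2)=w_{xx}-w_y$. Using this to eliminate $(V^2)_x$ in (3.4), we find

$$G(u)=2w_{xxx}-6w_{xy}+\Pi\big[3p-3u_x+6uV-4V^3\big].$$

Therefore

$$F(B_\kappa u)=\Big(1-\frac{\partial_x}\kappa+\frac{\partial_x^2-\partial_y}{2\kappa^2}+\frac{3\partial_x\partial_y-\partial_x^3}{6\kappa^3}\Big)w+hG(u)+\mathcal E_3 .$$

On the fixed frequency $k$, the operator in parentheses equals $\exp(-\partial_x/\kappa-\partial_y/(2\kappa^2))+O(\kappa^{-4})$. Since $F$ commutes with translations, the translation in the definition of $\Phi_\kappa$ cancels this exponential. It changes $hG_k(u)$ by $O(\kappa^{-4})$. ∎

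## 5. Proof of Theorem 1 for $s=-\frac12$

**Compactness.** Let $Q_0\subset\mathcal C$ be precompact in $\mathcal H^{-1/2}$, and choose $R$ with $Q_0\subset\mathcal A_R$. Let $Q$ be the set of $f\in\mathcal A_R$ for which there is $f_0\in Q_0$ with $\alpha(\lambda;f)=\alpha(\lambda;f_0)$ for all $|\lambda|\ge R$.

By Proposition 6, $Q$ is invariant under $S(t)$ and $\Phi_\kappa$. By (2.2), $[f]_r\le2[f_0]_r$ for $r\ge R$. So the closure $K$ of $Q$ is compact, by (2.5). It lies in $\{[f]_R\le\sqrt2\,\delta_1\}$.

The continuous functions $F_k$ separate the points of $K$, because (M) recovers $f$ from $v_R(f)$. By compactness, for sequences $f_n,f_n'\in K$,

$$F_k(f_n)-F_k(f_n')\to0\ \text{ for every }k\quad\Longrightarrow\quad\|f_n-f_n'\|_{-1/2}\to0.\tag{5.1}$$

**Comparison with the iterated Bäcklund map.** For $f\in Q$, Lemma 5 gives

$$F_k(S(t)f)=F_k(f)+\int_0^tG_k(S(t')f)\,dt'.\tag{5.2}$$

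Since $G_k$ is bounded, (5.1) shows that $S(t)f\to f$ as $t\to0$, uniformly on $Q$. Since $G_k$ is uniformly continuous on $K$, it follows that $F_k(S(h)f)=F_k(f)+hG_k(f)+o(h)$ uniformly on $Q$. With $h=1/(12\kappa^3)$, Proposition 7 yields

$$|F_k(\Phi_\kappa f)-F_k(S(h)f)|\le C_kh\big(\kappa\alpha(\kappa;f)+o(1)\big),\qquad f\in Q.$$

Let $0\le t\le T$ and $n=\lfloor t/h\rfloor$. Apply the last inequality to $\Phi_\kappa^mS((n-1-m)h)f$ for $0\le m<n$. All these functions lie in $Q$ and have the same value of $\alpha(\kappa;\cdot)$. Since $\Phi_\kappa$ and $S(h)$ commute, the resulting sum telescopes. Using (5.2) on $[nh,t]$, we obtain

$$|F_k(\Phi_\kappa^nf)-F_k(S(t)f)|\le C_kT\big(\kappa\alpha(\kappa;f)+o(1)\big)+C_kh,\tag{5.3}$$

where $o(1)\to0$ as $\kappa\to\infty$, uniformly in $f\in Q$ and $t$.

**Convergence.** Let $u_j\in\mathcal C$ converge to $u$ in $\mathcal H^{-1/2}$, and take $Q_0=\{u_j\}$. For fixed $\kappa$, only finitely many values of $n$ occur in (5.3). For each of them, $\Phi_\kappa^nu_j\to\Phi_\kappa^nu$, since $\Phi_\kappa$ is a continuous map of $K$ into itself. Also $\alpha(\kappa;u_j)\to\alpha(\kappa;u)$. Hence

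$$\limsup_{i,j\to\infty}\ \sup_{0\le t\le T}|F_k(S(t)u_i)-F_k(S(t)u_j)|\le2C_kT\big(\kappa\alpha(\kappa;u)+o(1)\big)+2C_kh .$$

The left side does not depend on $\kappa$. Since $\int_R^\infty\alpha(\kappa;u)\,d\kappa<\infty$, we have $\liminf_{\kappa\to\infty}\kappa\alpha(\kappa;u)=0$. So the left side is zero.

By (5.1), $S(\cdot)u_j$ is Cauchy in $C([0,T];\mathcal H^{-1/2})$. The symmetry $(t,x)\mapsto(-t,-x)$ gives the same on $[-T,0]$. Define $S(t)u$ to be the limit.

Interlacing two approximating sequences shows that the limit depends only on $u$. A diagonal argument shows that $u\mapsto S(\cdot)u$ is continuous into $C([-T,T];\mathcal H^{-1/2})$. The group law and the uniqueness of the extension follow by density.

For assertion 2, take $Q_0$ to be the set of all truncations to $|k|\le N$, $N\ge1$, of elements of the given precompact set. Then $Q_0$ is precompact, and the orbit of the given set lies in $K$. ∎

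**Remark.** Identity (5.2) passes to the limit, so the rough solutions satisfy (3.4) in the sense of distributions. Passing to the limit in (5.3) gives a product formula. If $u\in\mathcal H^{-1/2}$, $t\ge0$, and $\kappa_j\to\infty$ with $\kappa_j\alpha(\kappa_j;u)\to0$, then

$$S(t)u=\lim_{j\to\infty}\Phi_{\kappa_j}^{\lfloor12\kappa_j^3t\rfloor}u\qquad\text{in }\mathcal H^{-1/2}.$$

## 6. Proof of Theorem 1 for $-\frac12<s<0$

To propagate regularity in $x$ alone we use complex parameters

$$2\kappa=\sigma+i\nu,\qquad\sigma\in\mathbb R,\quad\nu\in\mathbb Z+\tfrac12,\quad\nu>10 .$$

Sums over $\nu$ run over half-integers. Note that $d_\kappa\ge|\xi+\nu|\ge\frac12$. Put

$$m(k)=|\sigma-z_k|+\nu,\qquad E(\sigma,\nu;u)^2=\sum_k\frac{|\hat u|^2}m,$$

$$\beta(\sigma,\nu;u)=\langle(M_\kappa^{-1}u)^2\rangle=\sum_k\frac{|\hat u|^2}{(\sigma+i\nu-\eta/\xi)^2+\xi^2}.$$

We use the same definition of $E$ for arbitrary real $\nu>0$.

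**Lemma 8.** *There is $\varepsilon_0>0$ with the following property. If $u$ is a smooth solution of (KP) and $E(\sigma,\nu;u(t'))\log\nu\le\varepsilon<\varepsilon_0$ for $0\le t'\le t$, then*

$$|\beta(\sigma,\nu;u(t))-\beta(\sigma,\nu;u(0))|\lesssim\varepsilon\,\big(q(\kappa;u(t))+q(\kappa;u(0))\big).$$

*Proof. Solving (M).* Let $\Gamma=\{k:d_\kappa(k)<\nu/4\}$. On $\Gamma$ we have $\xi<-\frac34\nu$ and $m\le3\nu$. Off $\Gamma$ we have $m\le9d_\kappa$. Summing first in $\eta$ gives

$$\sum_{k\in\Gamma}d_\kappa^{-2}\lesssim\sum_{|\xi+\nu|<\nu/4}\frac{|\xi|}{|\xi+\nu|}\lesssim\nu\log\nu.\tag{6.1}$$

Let $Z$ be the space of pairs $\mathbf v=(v_1,v_2)$ with $v_1=\Pi v_1$ and $\hat v_2$ supported in $\{\xi<-\frac34\nu\}$, normed by

$$\|\mathbf v\|_Z=\|m^{1/2}\hat v_1\|_{\ell^2}+\nu^{-1}\|\hat v_2\|_{\ell^1}.$$

With $\Pi_\Gamma$ the Fourier projection onto $\Gamma$, define

$$\mathcal Lf=\big(M_\kappa^{-1}(\Pi-\Pi_\Gamma)f,\ M_\kappa^{-1}\Pi_\Gamma f\big),\qquad\mathcal N(\mathbf v)=\mathcal L(v_1^2+2v_1v_2)+\big(0,\ M_\kappa^{-1}(v_2^2)\big).$$

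If $\mathbf v=\mathcal Lu-\mathcal N(\mathbf v)$, then $v=v_1+v_2$ solves (M). By (6.1) and Cauchy–Schwarz,

$$\|\mathcal Lf\|_Z\lesssim(\log\nu)^{1/2}\|m^{-1/2}\hat f\|_{\ell^2(\Lambda)} .$$

Since $m\ge d_{\sigma/2}$ and $m\ge\nu$, Lemma 3 gives $\|v_1\|_{L^3}+\nu^{1/2}\|v_1\|_{L^2}\lesssim\|\mathbf v\|_Z$. It also gives the first of the two bounds

$$\|m^{-1/2}\widehat{v_1v_1'}\|_{\ell^2(\Lambda)}\lesssim\|v_1\|_{L^3}\|v_1'\|_{L^3},\qquad\|m^{-1/2}\widehat{v_1v_2'}\|_{\ell^2(\Lambda)}\le\nu^{-1/2}\|v_1\|_{L^2}\|\hat v_2'\|_{\ell^1}.$$

The product $v_2v_2'$ has Fourier support in $\{\xi<-\frac32\nu\}$, where $d_\kappa\ge\nu/2$. So $\mathcal N$ is a quadratic map on $Z$ of norm $O((\log\nu)^{1/2})$.

For small $\varepsilon_0$, the contraction principle gives a fixed point with $(\log\nu)^{1/2}\|\mathbf v\|_Z\lesssim\varepsilon$. It depends smoothly on $u$ and commutes with translations. As in Lemma 4, $v$ is smooth in $(t,x,y)$.

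*The $L^2$ estimate.* Put $|\mathbf v|=\|v_1\|_{L^2}+\|v_2\|_{L^2}$ and $f=v_1(v_1+2v_2)$. By Lemma 3 and (6.1),

$$|\mathcal Lf|\lesssim\|f\|_{L^{6/5}}+(\nu\log\nu)^{1/2}\|f\|_{L^1}\lesssim\big(\|v_1\|_{L^3}+(\nu\log\nu)^{1/2}\|v_1\|_{L^2}\big)|\mathbf v|\lesssim\varepsilon|\mathbf v| .$$

Also $\|M_\kappa^{-1}(v_2^2)\|_{L^2}\lesssim\nu^{-1}\|\hat v_2\|_{\ell^1}\|v_2\|_{L^2}\lesssim\varepsilon|\mathbf v|$. Since $|\mathcal Lu|^2\le2q(\kappa;u)$, we get $\|v-M_\kappa^{-1}u\|_{L^2}\lesssim\varepsilon\,q(\kappa;u)^{1/2}$. Thus

$$|\langle v^2\rangle-\beta(\sigma,\nu;u)|\lesssim\varepsilon\,q(\kappa;u).$$

*Conservation.* By Lemma 5, it remains to check (3.3). A function $\rho$ as in (3.3) lies in the kernel of the operator

$$\rho\mapsto\rho+2M_\kappa^{-1}\Pi(v\rho)\qquad\text{on }\Pi L^2(\mathbb T^2;\mathbb C).$$

This operator is Fredholm of index zero, because $d_\kappa(k)\to\infty$ as $|k|\to\infty$ in $\Lambda$. Differentiating (M) with respect to $u$ shows that its range contains $M_\kappa^{-1}\mathcal C$, whose complex span is dense. So the operator is onto, and therefore injective. ∎

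### Two positive quantities built from $\beta$

The residue theorem gives

$$\int_{\mathbb R}\beta(\sigma,\nu;u)\,d\sigma=\pi\sum_{|\xi|>\nu}\frac{|\hat u|^2}{|\xi|}.\tag{6.2}$$

Next, fix $\sigma_0\in\mathbb R$ and put $\phi_k(n)=n/((\sigma_0-\eta/\xi)^2+n^2)$. Closing the contour downwards gives

$$\operatorname{Im}\int_{\mathbb R}\frac{\beta(\sigma,\nu;u)}{\sigma_0-\sigma+i\nu}\,d\sigma=\pi\sum_k\frac{|\hat u|^2}{|\xi|}\Big(\mathbf 1_{|\xi|<\nu}\,\phi_k(2\nu-|\xi|)-\phi_k(2\nu+|\xi|)\Big).$$

For $\nu=N+\frac12$, the right side equals $J_N-J_{N+1}$, where

$$J_N(\sigma_0;u)=\pi\sum_k\frac{|\hat u|^2}{|\xi|}\sum_{(N-|\xi|)_+<\nu'<N}\phi_k(2\nu'+|\xi|)$$

and $\nu'$ runs over half-integers. The inner sum has $\min(N,|\xi|)$ terms, and in each of them $2\nu'+|\xi|\sim N+|\xi|$. Therefore

$$J_N(\sigma_0;u)\sim e(\sigma_0,N;u):=\sum_k\frac{N|\hat u|^2}{(|\sigma_0-z_k|+N)^2}.\tag{6.3}$$

For smooth $u$ this tends to $0$ as $N\to\infty$, so

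$$J_N(\sigma_0;u)=\sum_{\nu>N}\operatorname{Im}\int_{\mathbb R}\frac{\beta(\sigma,\nu;u)}{\sigma_0-\sigma+i\nu}\,d\sigma.\tag{6.4}$$

From now on $N,N'\ge16$ are dyadic, $\theta=2s+1\in(0,1)$, and constants may depend on $s$. Comparing the weights on each frequency gives

$$e(\sigma,N;u)\le N^{-\theta}\|u\|_s^2,\qquad E(\sigma,\nu;u)^2\lesssim\sum_{N\ge\nu}e(\sigma,N;u),\qquad\sum_{j\in\mathbb Z}e(\sigma+jN,N;u)\lesssim\|u\|_{-1/2}^2.\tag{6.5}$$

We also have

$$\sum_{N<\nu<2N}\int_{|\sigma-\sigma_1|\le N}q(\kappa;u)\,d\sigma\lesssim N\log N\cdot e(\sigma_1,N;u).\tag{6.6}$$

Indeed, the coefficient of $|\hat u(k)|^2$ on the left is always at most $\pi\sum_{N<\nu<2N}|\xi+\nu|^{-1}\lesssim\log N$. It is $O(N^2|\sigma_1-z_k|^{-2})$ when $|\sigma_1-z_k|>10N$.

Let $\Pi_{>N}$ be the Fourier projection onto $\{|\xi|>N\}$.

**Proposition 9.** *Let $u$ be a smooth solution of (KP) with $\|u(0)\|_s\le A$. Let $N_0$ be the least dyadic number exceeding $C_*(1+A)^{4/\theta}$, where $C_*=C_*(s)$ is sufficiently large. Then for all $t\in\mathbb R$ and $N\ge N_0$,*

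$$\|u(t)\|_s^2\lesssim N_0^3A^2,\qquad\|\Pi_{>2N}u(t)\|_s^2\lesssim\|\Pi_{>N}u(0)\|_s^2+N^{-\theta/4}N_0^3A^3 .$$

*Proof.* We may assume $t\ge0$ and $A>0$. By (6.5), the function

$$b(t)=\sup_{\sigma\in\mathbb R,\ N\ge N_0}N^\theta e(\sigma,N;u(t))$$

is continuous, and $b(0)\le A^2$. Let $C_0\ge1$ be a large constant depending only on the constants in (6.3). Suppose that $b\le2C_0A^2$ on $[0,T]$. We show in two steps that $b\le C_0A^2$ there.

By (6.5), on $[0,T]$ we have

$$E(\sigma,\nu;u(t))\le C_1A\nu^{-\theta/2}\qquad(\nu\ge N_0),\tag{6.7}$$

with $C_1=C_1(s,C_0)$. For large $C_*$, Lemma 8 therefore applies to all $\sigma$ and all half-integers $\nu>N_0$, with $\varepsilon=\varepsilon_\nu:=C_1A\nu^{-\theta/2}\log\nu$.

*Step 1: the critical norm.* Let $\kappa$ be real. The inequality $d^{-1}\le N_0d^{-2}+(d+N_0)^{-1}$ and (6.7) give, for large $C_*$,

$$\|u(t)\|_{X_\kappa^*}^2\le N_0\,q(\kappa;u(t))+\delta^2/4 .$$

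Let $\Theta=\{\kappa\in\mathbb R:N_0\,q(\kappa;u(0))\le\delta^2/16\}$. By (2.3) and Chebyshev's inequality, $|\mathbb R\setminus\Theta|\lesssim N_0A^2\le N_0^2$.

Fix $\kappa\in\Theta$. As long as $\|u(t)\|_{X_\kappa^*}<\delta$, Lemma 5 and (2.2) give $q(\kappa;u(t))\le4q(\kappa;u(0))$, and hence $\|u(t)\|^2_{X_\kappa^*}\le\delta^2/2$. By continuity these bounds hold on all of $[0,T]$. Now (2.3) yields

$$\|u(t)\|_{-1/2}^2\lesssim N_0^2A^2.\tag{6.8}$$

*Step 2: closing the bootstrap.* Let $N\ge N_0$. By (6.4), Lemma 8 and (6.6),

$$|J_N(\sigma_0;u(t))-J_N(\sigma_0;u(0))|\lesssim\sum_{t'\in\{0,t\}}\ \sum_{N'\ge N}\varepsilon_{N'}\log N'\sum_{j\in\mathbb Z}\frac{e(\sigma_0+jN',N';u(t'))}{1+|j|}.$$

Use the bootstrap hypothesis for $|j|\le N'^3$, and use (6.5) and (6.8) for $|j|>N'^3$. This bounds the sum over $j$ by a constant times $C_0A^2N'^{-\theta}\log N'$. So for large $C_*$ the difference is at most

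$$C(s,C_0)\,A^3N^{-3\theta/2}(\log N)^3\le A^2N^{-\theta}.$$

By (6.3), $b\le C_0A^2$ on $[0,T]$. It follows that (6.7) and (6.8) hold for all $t\ge0$.

*Step 3: high frequencies.* Integrate the estimate of Lemma 8 in $\sigma$ and use (6.2):

$$\sum_{|\xi|>\nu}\frac{|\hat u(t)|^2}{|\xi|}\le\sum_{|\xi|>\nu}\frac{|\hat u(0)|^2}{|\xi|}+C\varepsilon_\nu\sum_k\frac{|\hat u(t)|^2+|\hat u(0)|^2}{|\xi+\nu|}.$$

Multiply by $\nu^{\theta-1}$ and sum over $\nu>N$. For the error term we use

$$\nu^{\theta-1}\varepsilon_\nu\lesssim AN^{-\theta/4}\nu^{7\theta/8-1},\qquad\sum_{\nu>0}\frac{\nu^{7\theta/8-1}}{|\xi+\nu|}\lesssim|\xi|^{7\theta/8-1}\log(2|\xi|)\lesssim|\xi|^{2s}.$$

The result is

$$\|\Pi_{>2N}u(t)\|_s^2\lesssim\|\Pi_{>N}u(0)\|_s^2+AN^{-\theta/4}\big(\|u(t)\|_s^2+A^2\big).\tag{6.9}$$

By (6.8), the frequencies $|\xi|\le2N_0$ contribute $O(N_0^3A^2)$ to $\|u(t)\|_s^2$. Add this to (6.9) with $N=N_0$. Since $AN_0^{-\theta/4}\le C_*^{-\theta/4}$, the term $\|u(t)\|_s^2$ on the right can be absorbed. This proves the first estimate. Inserting it into (6.9) proves the second. ∎

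We now finish the proof of Theorem 1. Let $Q_0\subset\mathcal C$ be precompact in $\mathcal H^s$. By Proposition 9, $\|\Pi_{>N}S(t)f\|_s\to0$ as $N\to\infty$, uniformly in $t\in\mathbb R$ and $f\in Q_0$. On the frequencies $|\xi|\le N$, the norms of $\mathcal H^s$ and $\mathcal H^{-1/2}$ are equivalent. So the precompactness and convergence statements of Section 5 hold in $\mathcal H^s$. Assertions 1 and 2 follow by the same density arguments. Assertion 3 follows from the first estimate of Proposition 9 and density. ∎

## 7. Proof of Theorem 2

We isolate a high-to-low interaction in the second Picard iterate, as in Bejenaru and Tao [14]. The remainder is controlled in a Wiener-type norm with Hölder regularity in time.

**An expansion of the solution.** For a smooth solution write $\hat u(t,k)=e^{it(\xi^3-3\eta^2/\xi)}f_k(t)$. Then $f=f^0+\mathcal D(f,f)$, where $f^0=f(0)$ and

$$\mathcal D(f,f')_k(t)=3i\xi\sum_{k_1+k_2=k}\int_0^te^{-i\Omega t'}f_{k_1}f'_{k_2}\,dt',\qquad\Omega=3\xi\xi_1\xi_2+\frac{3(\eta_1\xi-\eta\xi_1)^2}{\xi\xi_1\xi_2}.$$

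Fix $T>0$. For $0<\tau\le T$ define

$$|\phi|_\tau=\sup_{[0,\tau]}|\phi|+T^{1/2}\sup_{0\le t'<t\le\tau}\frac{|\phi(t)-\phi(t')|}{(t-t')^{1/2}},\qquad\|f\|_{(\tau)}=\sum_k|\xi|^{-1/2}|f_k|_\tau .$$

The norm $|\cdot|_\tau$ is submultiplicative. Split an interval $I\subset[0,\tau]$ into full periods of $e^{-i\Omega t}$ and one remainder, and subtract a constant from $\phi$ on each full period. This gives

$$\Big|\int_Ie^{-i\Omega t}\phi\,dt\Big|\lesssim|I|^{1/2}|\Omega|^{-1/2}|\phi|_\tau .$$

Since $|\Omega|\ge3|\xi\xi_1\xi_2|$, it follows that

$$\|\mathcal D(f,f')\|_{(\tau)}\lesssim T^{1/2}\|f\|_{(\tau)}\|f'\|_{(\tau)} .$$

Put $Y=\sum_k|\xi|^{-1/2}|f_k^0|$ and $\mu=T^{1/2}Y$. For a smooth solution, $\|f\|_{(\tau)}$ is continuous in $\tau$ and tends to $Y$ as $\tau\to0$. If $\mu$ is small, a continuity argument gives $\|f\|_{(T)}\le2Y$. Hence $\|f-f^0\|_{(T)}\lesssim\mu Y$, and

$$\|f-f^0-\mathcal D(f^0,f^0)\|_{(T)}\lesssim\mu^2Y.\tag{7.1}$$

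**The data.** For integers $1\le n\le N/4$, consider the sets of frequencies

$$\Sigma=\{N\le\xi\le N+3n,\ |\eta|\le2Nn\},\qquad\Sigma'=\{n\le\xi\le2n,\ |\eta|\le Nn\}.$$

Both have cardinality comparable to $Nn^2$. Take $f^0=a(\mathbf 1_\Sigma+\mathbf 1_{-\Sigma})$ with $a>0$. Then $u(0)\in\mathcal C$ and $Y\sim aN^{1/2}n^2$.

Every $k\in\Sigma'$ has $\gtrsim Nn^2$ representations $k=k_1+k_2$ with $k_1,k_2\in\Sigma\cup(-\Sigma)$. In all such representations $|\eta_1\xi-\eta\xi_1|\lesssim N^2n$, and so $|\Omega|\lesssim N^2n$. Choose $T=c/(N^2n)$, with $c$ a constant so small that $|\Omega|T\le1$ for all of them. Then each time integral in $\mathcal D(f^0,f^0)_k(T)$ has real part at least $a^2T/2$. Therefore

$$\sum_{k\in\Sigma'}|\xi|^{-1/2}|\mathcal D(f^0,f^0)_k(T)|\gtrsim n^{1/2}Ta^2(Nn^2)^2\sim T^{1/2}Y^2=\mu Y .$$

Choose $a$ so that $\mu$ is a small fixed constant. Then $Y\sim Nn^{1/2}$ and $a\sim N^{1/2}n^{-3/2}$. Since $f^0$ vanishes on $\Sigma'$, estimate (7.1) gives

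$$\sum_{k\in\Sigma'}|\xi|^{-1/2}|f_k(T)|\gtrsim Nn^{1/2}.$$

A direct computation and Cauchy–Schwarz now yield

$$\|u(0)\|_s\sim N^{1+s}n^{-1/2},\qquad\|u(T)\|_s\gtrsim N^{1/2}n^s .$$

For $s<-\frac12$ we have $4|s|(1-|s|)<1$. We can therefore choose $\gamma$ with

$$\max(0,\,2+2s)<\gamma<\frac1{2|s|}<1 .$$

Take $n=\lfloor N^\gamma\rfloor$ and let $N\to\infty$. Then $T\to0$, $\|u(0)\|_s\to0$ and $\|u(T)\|_s\to\infty$. ∎
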